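\documentclass[aip,jmp,reprint,amsmath,amssymb,onecolumn,nofootinbib]{revtex4-2}
\usepackage{bm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\mathi}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\WF}{\operatorname{WF}'}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\gh}{\mathrm{gh}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\Fey}{\mathrm{F}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\tp}{{\mathsf{T}}}
\allowdisplaybreaks

\begin{document}

\title{Heat kernel expansion and Hadamard states for massive gravity\\ in all linear covariant gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the propagators of linearized massive gravity on any globally hyperbolic Einstein spacetime of dimension $n \geq 3$, with all seven parameters of the linear covariant gauge left free, and give their heat kernel expansion to all orders. They exist precisely when the mass is not the partially massless one and an explicit polynomial of degree at most two does not vanish identically. We then prove that the expansion, so far formal in Lorentzian signature, belongs to time-ordered propagators that obey the field equations and Ward identities exactly. The corresponding two-point functions can be chosen positive on gauge-invariant observables if and only if the Higuchi bound holds. The construction also covers the partially massless and massless theories. In particular, it shows that linearized Einstein gravity has Hadamard states on every globally hyperbolic Einstein spacetime, with no assumption on the Cauchy surface.
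\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Renormalization in curved spacetime requires the short-distance behavior of propagators, and the heat kernel expansion supplies it in covariant form~\cite{dewitt,bv,vassilevich}. In a gauge theory, two further things are needed. One would like to know the expansion in as large a family of gauges as possible, so that the gauge independence of a result can be tested. In Lorentzian signature one must also know that there is a quantum state whose propagators have this expansion. Such a Hadamard state~\cite{radzikowski,sv} has to satisfy the Ward identities exactly, and it has to be positive on gauge-invariant observables.

For linearized Einstein gravity, Green's functions in general linear covariant gauges were found by Fr\"ob and Taslimi Tehrani~\cite{ft}. Ferrero, Fr\"ob and Lima~\cite{ffl} extended this to massive gravity in the Stueckelberg formulation. They wrote down a gauge fixing with seven parameters, fixed four of them to make the computation tractable, and obtained the propagators and their heat kernel expansion for the other three. As they point out, their Lorentzian expansion is formal. Traced coefficients for massive gravity on Einstein spaces are known to third order in the curvature~\cite{ddls,fecit,ff}, and heat kernels of non-minimal operators can be computed by a general curvature expansion~\cite{bkw}. These works give neither the propagators in the remaining gauges nor a state.

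The existence of states is a difficult question for spin 2. For scalar and Proca fields one can deform the spacetime into an ultrastatic one~\cite{fnw,mmv,fewster}, but the deformation violates the Einstein equations, on which the consistency of a spin-2 field rests. For the massless field, G\'erard, Murro and Wrochna~\cite{gmw} obtained gauge invariance and positivity up to smooth errors on analytic backgrounds. States have been constructed for compact Cauchy surfaces~\cite{gerard,gwds} and on four-dimensional asymptotically flat spacetimes~\cite{gmolw}, see also Ref.~\onlinecite{bdm}. The general case is listed as an open problem in Refs.~\onlinecite{schmid,cmss}. For the massive field we know of no existence result on general Einstein backgrounds.

In this work we settle both questions on every globally hyperbolic Einstein spacetime. We give the propagators and their expansion in closed form for all seven gauge parameters, together with the exact condition for their existence. We then show that the spin-2 field of mass $m \geq 0$ has a Hadamard state if and only if
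\begin{equation}
\label{eq:higuchi}
m = 0 \quad\text{or}\quad m^2 \geq \frac{2 \Lambda}{n-1} .
\end{equation}
This is the condition known from de Sitter space~\cite{higuchi}, but we assume no symmetry, bounded geometry or asymptotic structure. The proof builds on the work of Islam and Strohmaier~\cite{is} and of Fewster and Strohmaier~\cite{fs}, who construct states for wave operators on bundles with a positive definite metric. What has to be added is the treatment of an indefinite metric and of gauge invariance.

Section~\ref{sec:massivegravity} introduces the action and the gauge fixing, and Section~\ref{sec:propagators} derives the retarded and advanced propagators. Section~\ref{sec:heatkernel} collects what we need about Feynman parametrices and their coefficients. The states are constructed in Section~\ref{sec:states}, and Section~\ref{sec:expansion} combines these ingredients into the main result. We conclude in Section~\ref{sec:discussion}.

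\paragraph*{Conventions:} The signature is mostly plus and $[\nabla_\mu,\nabla_\nu] v_\rho = R_{\mu\nu\rho\sigma} v^\sigma$. The spacetime $\cM$ is smooth, connected and globally hyperbolic, of dimension $n \geq 3$. For complex tensor fields, $(u,v)$ is the integral of the metric contraction of $\bar{u}$ with $v$. This pairing is indefinite, and $\dagger$ denotes the adjoint with respect to it. We identify operators with their kernels, and write $\simeq$ for equality up to a smooth kernel.

\section{Massive gravity}
\label{sec:massivegravity}

We consider the Fierz--Pauli theory~\cite{fp,hinterbichler} on a background with
\begin{equation}
R_{\mu\nu} = \frac{\ell}{2} g_{\mu\nu} , \qquad \ell \equiv \frac{4 \Lambda}{n-2} .
\end{equation}
Unless stated otherwise $m > 0$, and we set
\begin{equation}
\lambda \equiv \frac{\ell}{m^2} , \qquad M^2 \equiv m^2 - \ell , \qquad \omega \equiv 2 (n-1) - (n-2) \lambda .
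\end{equation}
The inequality in Eq.~\eqref{eq:higuchi} then reads $\omega \geq 0$. At $\omega = 0$ the theory is partially massless and has an additional gauge symmetry~\cite{dn}.

\subsection{Action}

It is convenient to suppress indices. We write $(d f)_\mu = \nabla_\mu f$ and $(D v)_{\mu\nu} = \nabla_\mu v_\nu + \nabla_\nu v_\mu$, and denote the divergence by $\delta$, the trace by $\tr$ and multiplication with the metric by $g$. Thus $d^\dagger = - \delta$, $D^\dagger = - 2 \delta$ and $g^\dagger = \tr$. The Lichnerowicz operator acts on scalars, vectors and symmetric tensors as
\begin{equation}
L f = \nabla^2 f , \qquad L v_\mu = \Big( \nabla^2 - \frac{\ell}{2} \Big) v_\mu , \qquad L h_{\mu\nu} = ( \nabla^2 - \ell ) h_{\mu\nu} + 2 R_{\mu\rho\nu\sigma} h^{\rho\sigma} .
\end{equation}
It is symmetric and normally hyperbolic, and on an Einstein background it commutes with $d$, $D$, $\delta$, $g$ and $\tr$~\cite{lichnerowicz}. Apart from this, the algebra below uses only
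\begin{equation}
\label{eq:algebra}
\delta d = L , \qquad \delta g = d , \qquad \tr g = n , \qquad \tr D = 2 \delta , \qquad \delta D = L + \ell + d \delta .
\end{equation}

The Fierz--Pauli operator is
\begin{equation}
\label{eq:pfp}
P_\FP = \frac{1}{2} \left[ \mathcal{E} - m^2 ( 1 - g \tr ) \right] , \qquad \mathcal{E} \equiv \Big( 1 - \frac{1}{2} g \tr \Big) \Big( L + \ell - D \delta + \frac{1}{2} D d \tr \Big) .
\end{equation}
By Eq.~\eqref{eq:algebra}, the linearized Einstein operator $\mathcal{E}$ is symmetric and satisfies $\mathcal{E} D = 0$, $\delta \mathcal{E} = 0$ and $\tr \mathcal{E} = (n-2) [ \delta \delta - ( L + \ell/2 ) \tr ]$. This gives the constraints
\begin{equation}
\label{eq:constraints}
\delta P_\FP = - \frac{m^2}{2} ( \delta - d \tr ) , \qquad T^\dagger P_\FP = \frac{\omega m^2}{4} \tr , \qquad T \equiv g + \frac{n-2}{2 m^2} D d .
\end{equation}
With the Stueckelberg fields collected in $\Phi = (h,A,\phi)$, the action of Ref.~\onlinecite{ffl} is
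\begin{equation}
S = \frac{1}{2} ( U \Phi, P_\FP U \Phi ) , \qquad U \Phi \equiv h - \frac{1}{m} D A + \frac{1}{m^2} D d \phi .
\end{equation}
Its gauge symmetry is generated by
\begin{equation}
K (v,f) \equiv ( D v, \ m v + d f, \ m f ) , \qquad U K = 0 .
\end{equation}
Setting $\iota u \equiv (u,0,0)$, every configuration decomposes uniquely and locally as
\begin{equation}
\label{eq:split}
\Phi = \iota U \Phi + K \psi , \qquad \psi = \left( m^{-1} A - m^{-2} d \phi , \ m^{-1} \phi \right) .
\end{equation}

\subsection{BRST, gauge fixing and ghosts}

The ghost $c$, antighost $\bar{c}$ and auxiliary field $B$ each have a vector and a scalar component. The nonzero BRST transformations are $\mathsf{s} \Phi = K c$ and $\mathsf{s} \bar{c} = B$. We use the general gauge condition of Ref.~\onlinecite{ffl},
\begin{equation}
\chi \Phi \equiv \Big( \delta h - \frac{1}{2 \zeta} d \tr h - \theta m A + \sigma d \phi , \ \ \delta A + \beta m \phi - \frac{\gamma}{2} m \tr h \Big) ,
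\end{equation}
and add to the action the BRST-exact terms
\begin{equation}
\label{eq:gf}
S_\text{gf} + S_\gh = ( B, \chi \Phi ) + \frac{1}{2} ( B, Y B ) - ( \bar{c}, Q c ) , \qquad Y \equiv \diag(\xi,\alpha) , \qquad Q \equiv \chi K .
\end{equation}
The seven real numbers $\xi$, $\alpha$, $1/\zeta$, $\theta$, $\sigma$, $\beta$ and $\gamma$ are arbitrary. Since we keep $B$, Landau-type gauges with $\xi = 0$ or $\alpha = 0$ are included. The family solved in Ref.~\onlinecite{ffl} is
\begin{equation}
\label{eq:fflgauge}
\gamma = 1 , \qquad \theta = \xi , \qquad \beta = 0 , \qquad \sigma = \lambda .
\end{equation}

\section{Propagators}
\label{sec:propagators}

For every complex $z$, the operator $L - z$ is a bijection of the smooth fields with past compact support, and its inverse is the retarded Green's function~\cite{baer}. Hence $f(L)$ is defined on this space for every rational function $f$. It propagates into the causal future and commutes with $d$, $D$, $\delta$, $g$ and $\tr$. The same holds for future compact supports and advanced Green's functions. Each formula of this section is valid with either choice, made for all inverses at once, and $\dagger$ is understood to leave $f(L)$ unchanged.

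\subsection{Feynman-type gauges}
\label{sec:feynman}

We first pass to the variables $(\tilde{h},A,\phi)$ with $\tilde{h} = h - 2 g \phi/(n-2)$, in which the fields decouple in a suitable gauge~\cite{ddls,ffl}. The operators $U$ and $K$ become
\begin{equation}
\cU (\tilde{h},A,\phi) = \tilde{h} - \frac{1}{m} D A + \frac{2}{n-2} T \phi , \qquad \cK (v,f) = \Big( D v - \frac{2 m}{n-2} g f, \ m v + d f, \ m f \Big) .
\end{equation}
We define
\begin{equation}
\Box \equiv L - M^2 , \qquad \eta \equiv \diag\Big( \frac{1}{2} - \frac{1}{4} g \tr, \ 1, \ \frac{\omega}{n-2} \Big) , \qquad \cK^* \equiv \cK^\dagger \eta ,
\end{equation}
so that
\begin{equation}
\cK^* (\tilde{h},A,\phi) = \Big( - \delta \tilde{h} + \frac{1}{2} d \tr \tilde{h} + m A , \ \ \frac{m}{2} \tr \tilde{h} - \delta A + \frac{\omega m}{n-2} \phi \Big) .
\end{equation}
This equals $- \chi \Phi$ in the Feynman gauge $\xi = \alpha = \zeta = \theta = \sigma = \gamma = 1$, $\beta = \lambda - 1$. We then have
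\begin{equation}
\label{eq:system}
\Box \cK = \cK \Box , \qquad \cK^* \cK = - \Box , \qquad P_0 \equiv \cU^\dagger P_\FP \, \cU = \eta \left( \Box + \cK \cK^* \right) .
\end{equation}
The second identity follows from Eq.~\eqref{eq:algebra} and $\omega - n = (n-2) (1-\lambda)$. In the third, both sides are symmetric and annihilate $\cK$. By Eq.~\eqref{eq:split} it therefore suffices to compare their $\tilde{h} \tilde{h}$ components, and both equal $P_\FP$.

The field and ghost operators in Feynman gauge are thus $\eta \Box$ and $Q = \Box$. For $\omega \neq 0$, we multiply the third identity by $\cU \eta^{-1}$ from the left and by $\iota$ from the right, and obtain $N P_\FP = \Box = P_\FP N$ with the symmetric operator
\begin{equation}
\label{eq:N}
N \equiv \cU \eta^{-1} \cU^\dagger = 2 - \frac{2}{n-2} g \tr + \frac{1}{m^2} D D^\dagger + \frac{4}{(n-2) \omega} T T^\dagger .
\end{equation}
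The Fierz--Pauli propagator is therefore $G_\FP = N \Box^{-1}$.

The two exceptional masses fit the same scheme. For $\omega = 0$, Eq.~\eqref{eq:system} shows that $\phi$ drops out of the action, and we delete this component from $\cU$, $\cK$ and $\eta$. Then $\cU \cK (v,f) = - 2 m T f/(n-2)$, which is the partially massless symmetry. For $m = 0$ we keep only the tensor field and the vector parameter, so that $\cK = D$ and $P_0 = \mathcal{E}/2$. In both cases $\eta$ is invertible and Eq.~\eqref{eq:system} holds.

We will need two properties of $\cK$. Its principal symbol at a null covector $k$ is the injective map $(v,f) \mapsto \mathi ( k_\mu v_\nu + k_\nu v_\mu, k_\mu f, 0 )$, whose image we call $\mathcal{G}_k$. Complete $k$ to a null frame $k$, $l$, $e_i$ with $k \cdot l = -1$. The $\eta$-orthogonal complement $\mathcal{G}_k^\perp$ is given by $\tilde{h}_{kk} = \tilde{h}_{ki} = \sum_i \tilde{h}_{ii} = A_k = 0$, and on it
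\begin{equation}
\bar{u} \cdot \eta u = \frac{1}{2} \sum_{i,j} \lvert \tilde{h}_{ij} \rvert^2 + \sum_i \lvert A_i \rvert^2 + \frac{\omega}{n-2} \lvert \phi \rvert^2 ,
\end{equation}
where deleted components are omitted. The components $\tilde{h}_{kl}$, $\tilde{h}_{ll}$, $\tilde{h}_{li}$ and $A_l$, which do not appear, are exactly those of $\mathcal{G}_k$. This proves:
\begin{itemize}
\item[(K1)] If Eq.~\eqref{eq:higuchi} holds, then $\mathcal{G}_k \subset \mathcal{G}_k^\perp$ and $\eta$ is positive definite on $\mathcal{G}_k^\perp / \mathcal{G}_k$.
\end{itemize}
Next, $D v$ and $d f$ equal components of $\cK (v,f)$ up to undifferentiated terms, and
\begin{equation}
\nabla_\mu \nabla_\nu v_\rho = R_{\rho\nu\mu\sigma} v^\sigma + \frac{1}{2} \left[ \nabla_\mu (Dv)_{\nu\rho} + \nabla_\nu (Dv)_{\mu\rho} - \nabla_\rho (Dv)_{\mu\nu} \right] .
\end{equation}
This proves:
\begin{itemize}
\item[(K2)] For a gauge parameter $\psi$, the tensor $\nabla \nabla \psi$ is the sum of a pointwise linear function of $(\psi,\nabla \psi)$ and a differential operator applied to $\cK \psi$.
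\end{itemize}

\subsection{The ghost sector}

We return to $m > 0$ and a general gauge, and set $a \equiv 2 - 1/\zeta$ and $M_A^2 \equiv (\theta-\lambda) m^2$. The ghost operator is
\begin{equation}
Q = \begin{pmatrix} L - M_A^2 + (a-1) d \delta & (\sigma-\theta) m \, d \\ (1-\gamma) m \, \delta & L + \beta m^2 \end{pmatrix} .
\end{equation}
Let $\Pi \equiv 1 + d L^{-1} d^\dagger$ be the transverse projector, and let $\fd \equiv \diag(d,1)$. Every pair splits uniquely as $(v,f) = (\Pi v, 0) + \fd ( L^{-1} \delta v, f )$. On the first part $Q$ acts as $L - M_A^2$, and on the second we have $Q \fd = \fd \, \bm{q}(L)$ with
\begin{equation}
\bm{q}(z) \equiv \begin{pmatrix} a z - M_A^2 & (\sigma-\theta) m \\ (1-\gamma) m z & z + \beta m^2 \end{pmatrix} .
\end{equation}
Its determinant is
\begin{equation}
\label{eq:p}
p(z) = ( a z - M_A^2 ) ( z + \beta m^2 ) - (\sigma-\theta) (1-\gamma) m^2 z .
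\end{equation}
If $p$ is not the zero polynomial, $Q$ is therefore invertible. With $r(z) \equiv ( z - M_A^2 )^{-1}$, the ghost propagator is
\begin{equation}
\label{eq:ghostprop}
G_\gh = - Q^{-1} = - \diag\big( r(L), 0 \big) + \fd \, \bm{c}(L) \, \fd^\dagger , \qquad \bm{c} \equiv \bm{q}^{-1} \diag\Big( \frac{1}{z}, -1 \Big) - \diag\Big( \frac{r}{z}, 0 \Big) .
\end{equation}

\subsection{The field sector}
\label{sec:fields}

Assume that $\omega \neq 0$ and that $p$ is not zero. By the constraints~\eqref{eq:constraints}, the trace and divergence of the Fierz--Pauli propagator are local:
\begin{equation}
\tr G_\FP = \frac{4}{\omega m^2} T^\dagger , \qquad \delta G_\FP = \frac{1}{m^2} D^\dagger + \frac{4}{\omega m^2} d T^\dagger .
\end{equation}
Consequently $Z \equiv \chi \iota G_\FP$ is a differential operator, and so is $X \equiv \chi \iota Z^\dagger$. To compute them, we introduce $\bm{a} \equiv ( a, - \gamma m )^\tp$, $\bm{e} \equiv (1,0)^\tp$ and $t(z) \equiv n + (n-2) z/m^2$. Equation~\eqref{eq:algebra} gives $\tr T = t(L)$ and $\delta T = d \, [ t(L) - \omega/2 ]$, and thus
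\begin{equation}
\label{eq:Z}
Z = \frac{1}{m^2} \begin{pmatrix} D^\dagger \\ 0 \end{pmatrix} + \frac{2}{\omega m^2} \fd \, \bm{a} \, T^\dagger , \qquad \chi \iota T = \frac{1}{2} \fd \left[ t(L) \bm{a} - \omega \bm{e} \right] , \qquad \chi \iota D = \begin{pmatrix} L + \ell + d d^\dagger \\ 0 \end{pmatrix} - \fd \, \bm{a} \, d^\dagger .
\end{equation}
With the notation $\bm{x} \vee \bm{y} \equiv \bm{x} \bm{y}^\tp + \bm{y} \bm{x}^\tp$, it follows that
\begin{equation}
\label{eq:X}
X - Y = \diag\left( \Big[ \frac{L}{m^2} + \lambda - \xi \Big] \Pi, 0 \right) + \fd \left[ \frac{t(L)}{\omega m^2} \bm{a} \bm{a}^\tp - \frac{\bm{a} \vee \bm{e}}{m^2} + \diag\Big( \frac{\xi-\lambda}{L}, - \alpha \Big) \right] \fd^\dagger .
\end{equation}

We now substitute
\begin{equation}
\label{eq:redef}
\Phi = \iota ( u - Z^\dagger B ) + K \psi .
\end{equation}
By Eq.~\eqref{eq:split}, this change of variables is local and has a local inverse. Since $Z P_\FP = \chi \iota$, the terms that mix $u$ and $B$ cancel, leaving
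\begin{equation}
\label{eq:decoupled}
S + S_\text{gf} = \frac{1}{2} ( u, P_\FP u ) + ( B, Q \psi ) + \frac{1}{2} \big( B, (Y-X) B \big) .
\end{equation}
In every gauge, the theory is thus the sum of a Fierz--Pauli field $u$ with $\mathsf{s} u = 0$ and a BRST quartet~\cite{ko} with $\mathsf{s} \psi = c$ and $\mathsf{s} \bar{c} = B$. The operator acting on $(\psi,B)$ is triangular, and
\begin{equation}
\label{eq:quartet}
\begin{pmatrix} 0 & Q^\dagger \\ Q & Y-X \end{pmatrix}^{-1} = \begin{pmatrix} Q^{-1} (X-Y) (Q^\dagger)^{-1} & Q^{-1} \\ (Q^\dagger)^{-1} & 0 \end{pmatrix} .
\end{equation}
Undoing the substitution, we find
\begin{equation}
\label{eq:master}
G_{\Phi\Phi} = \iota G_\FP \iota^\dagger + K Q^{-1} (X-Y) (Q^\dagger)^{-1} K^\dagger - K Q^{-1} Z \iota^\dagger - \iota Z^\dagger (Q^\dagger)^{-1} K^\dagger .
\end{equation}
This has the structure of DeWitt's formula for a change of gauge~\cite{dewitt,bv}. Because $Z$ and $X$ are local, it can be evaluated completely.

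For this we introduce
\begin{equation}
\mathsf{D}_1 \equiv \begin{pmatrix} D & 0 \\ 0 & 1 \\ 0 & 0 \end{pmatrix} , \qquad \mathsf{D}_0 \equiv \begin{pmatrix} g & D d & 0 & 0 \\ 0 & 0 & d & 0 \\ 0 & 0 & 0 & 1 \end{pmatrix} , \qquad ( \bm{u}_1, \bm{u}_2 ) \equiv \begin{pmatrix} 0 & 0 \\ 1 & 0 \\ m & 1 \\ 0 & m \end{pmatrix} \bm{q}^{-1} ,
\end{equation}
and the columns
\begin{equation}
\bm{w} \equiv a \bm{u}_1 - \gamma m \bm{u}_2 , \qquad \bm{T} \equiv \Big( 1, \frac{n-2}{2 m^2}, 0, 0 \Big)^\tp , \qquad \bm{\epsilon} \equiv (0,1,0,0)^\tp .
\end{equation}
They are chosen such that $K Q^{-1} \fd = \mathsf{D}_0 ( \bm{u}_1, \bm{u}_2 )$, $\iota T = \mathsf{D}_0 \bm{T}$ and $\iota D d = \mathsf{D}_0 \bm{\epsilon}$. We insert Eqs.~\eqref{eq:N}, \eqref{eq:Z} and~\eqref{eq:X} into Eq.~\eqref{eq:master}, writing $D^\dagger = \Pi D^\dagger - d L^{-1} (Dd)^\dagger$ in $Z$. Since $z/m^2 + \lambda - \xi = 1/(m^2 r) + \theta - \xi$, the terms containing $\Pi$ add up to $\mathsf{D}_1 \bm{v}(L) \Pi \, \mathsf{D}_1^\dagger$ with
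\begin{equation}
\bm{v} \equiv r \begin{pmatrix} - m^{-2} & 0 \\ 0 & 1 \end{pmatrix} + (\theta-\xi) r^2 \begin{pmatrix} 1 & m \\ m & m^2 \end{pmatrix} .
\end{equation}
Expanding $\Pi$ again and collecting the scalar terms, we arrive at
\begin{subequations}
\label{eq:fieldprop}
\begin{align}
G_{\Phi\Phi} &= \iota \Big( 2 - \frac{2}{n-2} g \tr \Big) \Box^{-1} \iota^\dagger + \mathsf{D}_1 \tilde{\bm{v}}(L) \mathsf{D}_1^\dagger + \mathsf{D}_0 \, \bm{s}(L) \, \mathsf{D}_0^\dagger , \\
\tilde{\bm{v}} &\equiv \bm{v} + \diag\Big( \frac{1}{m^2 ( z - M^2 )}, 0 \Big) , \\
\bm{s} &\equiv \frac{4 \, \bm{T} \bm{T}^\tp}{(n-2) \omega ( z - M^2 )} + \frac{t \, \bm{w} \bm{w}^\tp - 2 \, \bm{w} \vee \bm{T}}{\omega m^2} - \frac{1}{m^2} \bm{u}_1 \vee \Big( \bm{w} - \frac{\bm{\epsilon}}{z} \Big) \nonumber \\
&\quad+ \frac{\xi-\lambda}{z} \bm{u}_1 \bm{u}_1^\tp - \alpha \, \bm{u}_2 \bm{u}_2^\tp + \frac{1}{z} \diag( 0, \bm{v}, 0 ) .
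\end{align}
\end{subequations}
The only squared masses that occur are $0$, $M^2$, $M_A^2$ and the roots of $p$, which may be complex or coincide. For example, the propagator of $\phi$ is $s_{44}(L)$ with
\begin{equation}
\label{eq:s44}
s_{44} = \frac{m^2}{p^2} \Big[ \frac{t}{\omega} ( a z - \gamma M_A^2 )^2 - 2 (1-\gamma) z ( a z - \gamma M_A^2 ) + (1-\gamma)^2 (\xi-\lambda) m^2 z - \alpha ( a z - M_A^2 )^2 \Big] .
\end{equation}

In the family~\eqref{eq:fflgauge} one has $p = z ( a z - M_A^2 )$ and $\bm{w} = (0,1,0,-m^2)^\tp/z$, and for instance
\begin{equation}
s_{44} = \frac{n-2}{\omega z} + \Big( \frac{n}{\omega} - \alpha \Big) \frac{m^2}{z^2} , \quad s_{14} = \frac{2}{\omega z} , \quad s_{34} = \frac{( 1 - \alpha a ) m}{z ( a z - M_A^2 )} , \quad s_{23} = \frac{( 1 - \alpha a ) M_A^2}{m z ( a z - M_A^2 )^2} .
\end{equation}
After decomposition into partial fractions, these agree with Ref.~\onlinecite{ffl}, whose mass derivatives correspond to the double poles. In Feynman gauge $\bm{q} = ( z - M^2 ) \bm{1}$, and Eq.~\eqref{eq:fieldprop} reduces to $\eta^{-1} \Box^{-1}$ in the variables $(\tilde{h},A,\phi)$.

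Our two assumptions are also necessary. Let $f \neq 0$ be a test function, and recall that a nonzero polynomial in $L$ is injective on test functions. If $p$ is zero, then $\psi = \fd \, ( L + \beta m^2, - (1-\gamma) m L )^\tp f$ is nonzero and $Q \psi = 0$, and we take $\Phi = K \psi$. If $p$ is not zero but $\omega = 0$, then $P_\FP T = 0$ by Eq.~\eqref{eq:constraints}, and we take
\begin{equation}
\Phi = \iota T p(L) f - \frac{1}{2} K \fd \, ( t \, p \, \bm{q}^{-1} \bm{a} )(L) f .
\end{equation}
This has compact support because $p \, \bm{q}^{-1}$ is a polynomial, and $\chi \Phi = 0$ by Eq.~\eqref{eq:Z}. In both cases $\Phi$, together with $B = 0$, is a nonzero solution of compact support, which rules out a retarded or advanced Green's function. We conclude that \emph{for $m > 0$, retarded and advanced propagators exist if and only if $\omega \, p(z)$ is not the zero polynomial.}

\subsection{Auxiliary fields and Ward identities}

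From Eqs.~\eqref{eq:redef} and~\eqref{eq:quartet} we also read off
\begin{equation}
\label{eq:wardret}
G_{\Phi B} = K Q^{-1} = - K G_\gh , \qquad G_{BB} = 0 ,
\end{equation}
which are the Ward identities associated with $\mathsf{s} ( \Phi \bar{c} )$ and $\mathsf{s} ( B \bar{c} )$. Moreover, $U K = 0$ implies $U G_{\Phi\Phi} U^\dagger = G_\FP$ in every gauge.

\section{Heat kernel}
\label{sec:heatkernel}

The algebra above relies on the uniqueness of retarded and advanced solutions. Time-ordered propagators are not unique, and cannot in general be composed. We therefore define them through their singularities, which also gives the heat kernel expansion a precise meaning.

\subsection{Feynman kernels}
\label{sec:kernels}

Let $\cC^\pm$ be the set of pairs $(x,k;x',k')$ of nonzero null covectors that are related by the geodesic flow, with $k^\mu$ future pointing for $\cC^+$ and past pointing for $\cC^-$. Given a retarded and an advanced kernel, we call $G^\Fey$ a \emph{Feynman kernel} for them if
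\begin{equation}
\label{eq:feynmandef}
\WF( G^\Fey - G^\adv ) \subset \cC^+ , \qquad \WF( G^\Fey - G^\ret ) \subset \cC^- .
\end{equation}
Here $\WF$ is the wave front set with the sign of $k'$ reversed. Since $\cC^+$ and $\cC^-$ are disjoint, a Feynman kernel is unique up to a smooth kernel. The conditions are preserved under sums and under differential operators acting on either argument.

We use two known results for a normally hyperbolic operator $P = \nabla^2 + \text{(potential)}$ on a complex vector bundle over $\cM$, which need not be symmetric.
\begin{itemize}
\item[(F1)] A Feynman kernel exists, and the two differences in Eq.~\eqref{eq:feynmandef} are Fourier integral operators of order $-3/2$ associated with $\cC^\pm$. See Ref.~\onlinecite{dh}, Secs.~6.5 and 6.6, and for bundles Ref.~\onlinecite{is}, Thm.~1.2, and Ref.~\onlinecite{fs}, Sec.~1.
\item[(F2)] Near the diagonal $G^\Fey \sim \sqrt{\Delta} \sum_{k \geq 0} A_k I_k$, in the sense that the remainder has any prescribed number of continuous derivatives once enough terms are subtracted~\cite{radzikowski,sv,bs}.
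\end{itemize}
In (F2), $\Delta$ is the van Vleck--Morette determinant, $A_0$ is the parallel propagator, and the other heat kernel coefficients are the smooth solutions of
\begin{equation}
\label{eq:transport}
( \nabla^\mu \Omega \, \nabla_\mu + k ) A_k = \Delta^{-1/2} P \big( \Delta^{1/2} A_{k-1} \big) ,
\end{equation}
where $\Omega$ is Synge's world function. With $\nu \equiv k + 1 - n/2$, the distributions $I_k$ are
\begin{equation}
I_k = \frac{- \mathi}{(4\pi)^{n/2}} \times \begin{cases} - (-\Omega/2)^\nu \ln( \Omega + \mathi 0 ) / \nu! & \text{if } \nu \in \{0,1,2,\ldots\} , \\ \Gamma(-\nu) \, [ ( \Omega + \mathi 0 )/2 ]^\nu & \text{otherwise.} \end{cases}
\end{equation}
Up to smooth terms, they are the proper time integrals of the terms of the Schwinger--DeWitt series, cut off at large proper time.

\subsection{Coefficients for rational functions}

Let $f$ be a rational function, with expansion $f(z) = f_\text{pol}(z) + \sum_{j \geq 0} f_j z^{-j-1}$ at infinity. Using a companion matrix $\bm{J}$ of its denominator, we can write $f - f_\text{pol} = \bm{b}^\tp ( z - \bm{J} )^{-1} \bm{b}'$ with constant columns $\bm{b}$ and $\bm{b}'$, so that $f_j = \bm{b}^\tp \bm{J}^j \bm{b}'$. The system $L - \bm{J}$ is normally hyperbolic. If $A^{(s)}_k$ are the coefficients of $L$ for spin $s$, substitution into Eq.~\eqref{eq:transport} shows that those of $L - \bm{J}$ are $\sum_{j \leq k} (-\bm{J})^j A^{(s)}_{k-j} / j!$. By (F1) and (F2), $f(L)$ therefore has a Feynman kernel, whose expansion is
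\begin{equation}
\label{eq:rational}
\mathcal{H}^{(s)}[f] \equiv f_\text{pol}(L) + \sqrt{\Delta} \sum_{k=0}^\infty I_k \sum_{j=0}^k \frac{(-1)^j}{j!} f_j \, A^{(s)}_{k-j} .
\end{equation}
The first term is supported on the diagonal. The $f_j$ are found by long division, so the poles of $f$ are never needed.

\subsection{Exact bisolutions}
\label{sec:bisolutions}

Let $P$ be a real symmetric differential operator that has retarded and advanced Green's functions and a Feynman kernel, and set $E \equiv G^\ret - G^\adv$. A \emph{Hadamard bisolution} of $P$ is a kernel
\begin{equation}
\label{eq:bisolution}
W = \mu + \frac{\mathi}{2} E \quad\text{with}\quad \mu = \bar{\mu} = \mu^\dagger , \qquad P \mu = 0 , \qquad \WF(W) \subset \cC^+ .
\end{equation}
Complex conjugation exchanges $\cC^+$ and $\cC^-$. Hence $G^\adv - \mathi W$ is a Feynman kernel and an exact Green's function, namely the time-ordered propagator belonging to $W$. For the same reason, a real kernel with $\WF \subset \cC^+$ is smooth.

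To construct a Hadamard bisolution, take $H \equiv \mathi ( G^\Fey - G^\adv )$. It is determined up to smooth terms by $\WF(H) \subset \cC^+$ and $\WF( H - \mathi E ) \subset \cC^-$. The kernels $H^\dagger$ and $\bar{H} + \mathi E$ have the same properties. It follows that $H \simeq \mu' + \mathi E/2$, where $\mu'$ is the real symmetric part of $H$, and that $P \mu'$ is smooth.

Choose a smooth function $\vartheta$ such that $\vartheta$ has past compact and $1 - \vartheta$ future compact support. Then
\begin{equation}
\label{eq:rightinverse}
G^\vartheta \equiv G^\ret \vartheta + G^\adv ( 1 - \vartheta )
\end{equation}
is a continuous right inverse of $P$ on all smooth fields~\cite{baer}. Applying $1 - G^\vartheta P$ to both arguments of $\mu'$ changes it by a smooth kernel, and the result $\mu$ satisfies Eq.~\eqref{eq:bisolution}.

\subsection{Restriction to a Cauchy surface}
\label{sec:cauchy}

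Let $\Sigma$ be a smooth spacelike Cauchy surface with future unit normal $\hat{n}$, and let $\rho$ denote restriction to $\Sigma$. Each nonzero covector $\bm{k}$ on $\Sigma$ is the tangential part of exactly one future pointing null covector $k$, and $k \cdot \hat{n} = - \lvert \bm{k} \rvert$. Let $W$ be a Hadamard bisolution of $\eta \Box$. For $\Box$ itself the following holds with $\eta = 1$.

The normal of $\Sigma$ is not null, and each inextendible null geodesic crosses $\Sigma$ once and transversally. By (F1) and the composition theorem for Fourier integral operators (Ref.~\onlinecite{hormander}, Sec.~25.2), both $C \equiv \rho W \rho^\dagger$ and $\rho \bar{W} \rho^\dagger$ are therefore pseudodifferential operators of order $-1$ on $\Sigma$. The difference $W - \bar{W} = \mathi E$ vanishes on $\Sigma \times \Sigma$, and its normal derivative there is $- \mathi \eta^{-1}$. A normal derivative multiplies the principal symbols of $W$ and $\bar{W}$ by $- \mathi \lvert \bm{k} \rvert$ and $\mathi \lvert \bm{k} \rvert$. Hence $C$ has principal symbol $\eta^{-1} / ( 2 \lvert \bm{k} \rvert )$ and is elliptic.

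From now on, pseudodifferential operators on $\Sigma$ are replaced by properly supported representatives, and their inverses are parametrices. We define
\begin{equation}
V \equiv W \rho^\dagger C^{-1} , \qquad \Box V \simeq 0 , \qquad \rho V \simeq 1 .
\end{equation}
The singular support of $V$ consists of causally related points, and the points of $\Sigma$ causally related to a compact set form a compact set. After a smooth modification of its kernel, $V$ thus acts continuously on all smooth fields on $\Sigma$, and $V^\dagger$ maps test fields to test fields. All compositions below are then defined and respect $\simeq$.

Now let $F$ be a Fourier integral operator associated with $\cC^+$, or with its restriction to $\cM \times \Sigma$, such that $\Box F \simeq 0$ and $\rho F \simeq 0$. Its principal symbol obeys a homogeneous linear transport equation along null geodesics (Ref.~\onlinecite{dh}, Thm.~5.3.1, and Ref.~\onlinecite{is} for bundles) and vanishes over $\Sigma$. It therefore vanishes everywhere, and induction on the order gives $F \simeq 0$. Taking $F = W - V \rho W$ and using $\rho W \simeq C V^\dagger$, we obtain
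\begin{equation}
\label{eq:factor}
W \simeq V C V^\dagger .
\end{equation}

\section{Hadamard states}
\label{sec:states}

We now work in the Feynman gauge of Section~\ref{sec:feynman}, with any mass $m \geq 0$. The gauge-invariant linear observables are the fields smeared with elements of
\begin{equation}
\mathcal{T} \equiv \{ \text{complex test fields } j \text{ with } \cK^\dagger j = 0 \} .
\end{equation}
Those in the subspace $\mathcal{T}_0 \equiv \{ P_0 u : u \text{ a test field} \}$ vanish by the equation of motion. We seek Hadamard bisolutions $W$ of $\eta \Box$ and $W_\gh$ of the ghost operator $\Box$ that satisfy
\begin{gather}
\cK^* W = W_\gh \cK^\dagger , \qquad W \eta \cK = \cK W_\gh , \label{eq:ward} \\
( j, W j ) \geq 0 \quad\text{for all } j \in \mathcal{T} . \label{eq:positive}
\end{gather}
Since $B = \cK^* \Phi$ on shell and $\langle c \bar{c} \rangle = - W_\gh$, Eqs.~\eqref{eq:ward} are the Ward identities. They imply
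\begin{equation}
\label{eq:null}
W P_0 = \cK W_\gh \cK^* , \qquad\text{and hence}\qquad ( j, W j_0 ) = 0 \quad\text{for } j \in \mathcal{T} , \ j_0 \in \mathcal{T}_0 .
\end{equation}
Together with Eq.~\eqref{eq:positive}, this says that $W$ is the two-point function of a quasifree Hadamard state on the algebra of gauge-invariant observables~\cite{hs,gwym,gerard}. We start from the bisolutions of Section~\ref{sec:bisolutions} and correct them by smooth kernels, first to obtain Eq.~\eqref{eq:ward} and then Eq.~\eqref{eq:positive}.

We need two standard facts about Fr\'echet spaces.
\begin{itemize}
\item[(A1)] A continuous linear map between Fr\'echet spaces has closed range if its transpose has weakly closed range. The range is then the annihilator of the kernel of the transpose. For separable spaces, weak closedness can be tested on equicontinuous sequences (Ref.~\onlinecite{schaefer}, IV.7.7 and IV.6.4).
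\item[(A2)] Let $\mathcal{X}$ and $\mathcal{Y}$ be closed subspaces of spaces of smooth fields. By nuclearity, the smooth kernels that lie in $\mathcal{X}$ in the first argument and in $\mathcal{Y}$ in the second form the completed projective tensor product. Each of them is therefore a sum $\sum_i \kappa_i \, a_i \otimes b_i$ with $\sum_i \lvert \kappa_i \rvert < \infty$ and null sequences $a_i \in \mathcal{X}$, $b_i \in \mathcal{Y}$ (Ref.~\onlinecite{treves}, Thm.~45.1 and Ch.~50).
\end{itemize}
By the open mapping theorem, null sequences lift to null sequences along a continuous surjection of Fr\'echet spaces. Hence (A2) allows us to lift smooth kernels in either argument.

\subsection{Ward identities}
\label{sec:exactward}

Let $\Sol$ and $\Sol_\gh$ be the spaces of all real smooth solutions of $\Box u = 0$ for fields and for gauge parameters. No condition is imposed at infinity. We first determine the range of $\cK^* \colon \Sol \to \Sol_\gh$, following Malgrange's method for elliptic equations on open manifolds~\cite{malgrange}.

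Cauchy data identify these spaces with spaces of smooth fields on $\Sigma$, and the symplectic forms identify their duals with compactly supported distributional data. Since the wave equation eliminates second normal derivatives, $\cK$ and $\cK^*$ act on data as differential operators. They are transposes of each other. Indeed, let $E$ be the commutator function of $\Box$. The symplectic product of $E f$ with $w \in \Sol_\gh$ is $(f,w)$, that of $E \eta^{-1} j$ with $u \in \Sol$ is $(j,u)$, and we have $( f, \cK^* u ) = ( \eta \cK f, u )$ and $E \cK f = \cK E f$.

For data $\psi$ of a gauge parameter, let $y(\psi)$ be the restriction of $(\psi,\nabla \psi)$ to $\Sigma$. By (K2),
\begin{equation}
\label{eq:connection}
\mathfrak{D} \, y(\psi) = \mathfrak{b} \, \cK \psi ,
\end{equation}
where $\mathfrak{D}$ is a connection on a vector bundle over $\Sigma$ and $\mathfrak{b}$ is a differential operator acting on data. A parallel section is smooth, and on a connected open set it is determined by its value at one point. The space $\mathcal{Z}$ of compactly supported data with $\cK \psi = 0$ is thus finite-dimensional and consists of smooth data. It is trivial unless $\Sigma$ is compact.

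Consider compactly supported distributional data $\psi_i$ such that the sequence $\cK \psi_i$ is equicontinuous and weakly convergent. The $\cK \psi_i$ are then supported in one compact set $\Sigma_0$ and bounded in some Sobolev space. Adding to $\Sigma_0$ the relatively compact components of its complement leaves it compact, so we may assume that there are none. On each component of $\Sigma \setminus \Sigma_0$, the section $y_i \equiv y(\psi_i)$ is parallel and vanishes somewhere. It is therefore supported in $\Sigma_0$.

By Eq.~\eqref{eq:connection}, $\mathfrak{D} y_i$ is bounded in some $H^s$. Since a connection has injective symbol, $y_i \in H^{s+1}$, and sections supported in $\Sigma_0$ obey
\begin{equation}
\label{eq:estimate}
\lVert y \rVert_{s+1} \leq \text{const} \left( \lVert \mathfrak{D} y \rVert_s + \lVert y \rVert_s \right) .
\end{equation}
Subtracting elements of $\mathcal{Z}$, we make $y_i$ orthogonal to $y(\mathcal{Z})$ in $H^{s+1}$. Suppose that $\lVert y_i \rVert_{s+1} \to \infty$ along a subsequence. By Rellich's lemma and Eq.~\eqref{eq:estimate}, a subsequence of $y_i / \lVert y_i \rVert_{s+1}$ then converges in $H^{s+1}$. Its limit has norm one, lies in $y(\mathcal{Z})$ and is orthogonal to $y(\mathcal{Z})$, which is impossible. The $\psi_i$ are thus bounded, and a weak limit point $\psi$ satisfies $\cK \psi = \lim \cK \psi_i$.

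We can now apply (A1). Writing a real basis of $\mathcal{Z}$ as $E f_b$ with test fields $f_b$, we obtain
\begin{equation}
\label{eq:range}
\cK^* \Sol = \mathcal{R} \equiv \{ w \in \Sol_\gh : ( f_b, w ) = 0 \text{ for all } b \} .
\end{equation}

Let $\mu_0$ and $\mu_\gh$ be the real parts of Hadamard bisolutions for the fields and the ghosts. Choose $w_b \in \Sol_\gh$ with $( f_b, w_{b'} ) = \delta_{bb'}$, and apply $1 - \sum_b w_b ( f_b, \cdot )$ to both arguments of $\mu_\gh$. This adds a smooth real symmetric bisolution and achieves $\mu_\gh f_b = 0$. The commutator functions satisfy the Ward identities, so the error in the first of Eqs.~\eqref{eq:ward} is
\begin{equation}
F_1 \equiv \cK^* \mu_0 - \mu_\gh \cK^\dagger .
\end{equation}
This kernel is real with $\WF(F_1) \subset \cC^+$, and is thus a smooth bisolution. Both of its terms map test fields into $\mathcal{R}$, so it lies in $\mathcal{R}$ in its first argument. By Eq.~\eqref{eq:range} and (A2), there is a smooth real bisolution $s_1$ with $\cK^* s_1 = - F_1$.

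For $\mu_1 \equiv \mu_0 + s_1$ the first Ward identity holds, and the error in the second is
\begin{equation}
F_2 \equiv \mu_1 \eta \cK - \cK \mu_\gh = F_1^\dagger + s_1 \eta \cK .
\end{equation}
This is a smooth bisolution that lies in $\mathcal{R}$ in its second argument. In its first argument it lies in the closed subspace $\ker \cK^* \subset \Sol$, because
\begin{equation}
\cK^* F_2 = \mu_\gh \cK^* \cK - \cK^* \cK \mu_\gh = 0 .
\end{equation}
Lifting in the second argument gives a smooth real bisolution $s_2$ with $s_2 \eta \cK = - F_2$ and $\cK^* s_2 = 0$. Then $\mu_1 + s_2$ satisfies both identities. Since they are adjoints of each other, so does its symmetric part. Hence \emph{for every $m \geq 0$ there are Hadamard bisolutions that satisfy the Ward identities~\eqref{eq:ward} exactly.}

\subsection{Positivity up to smooth terms}

We now assume Eq.~\eqref{eq:higuchi} and take the bisolutions just constructed. Let $C$, $V$ and $C_\gh$, $V_\gh$ be the associated operators of Section~\ref{sec:cauchy}. The operator $\hat{K} \equiv \rho \cK V_\gh$ on $\Sigma$ has order one, and its principal symbol is that of $\cK$ at the null covector $k$. The argument leading to Eq.~\eqref{eq:factor}, applied to $F = \cK V_\gh - V \hat{K}$, gives
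\begin{equation}
\label{eq:intertwine}
\cK V_\gh \simeq V \hat{K} .
\end{equation}
Restricting the first Ward identity to $\Sigma \times \Sigma$ yields $\rho \cK^* V C \simeq C_\gh \hat{K}^\dagger$. Therefore $C_\gh \hat{K}^\dagger C^{-1} \hat{K} \simeq \rho \cK^* \cK V_\gh \simeq 0$, and since $C_\gh$ is elliptic,
\begin{equation}
\label{eq:isotropic}
\hat{K}^\dagger C^{-1} \hat{K} \simeq 0 .
\end{equation}

The pure gauge modes thus have zero norm to all orders. We split them off together with a dual set of null modes, as in the Witt decomposition of a quadratic form. Let $J$ be the reflection $\hat{n} \mapsto - \hat{n}$ acting on tensors along $\Sigma$, so that $\bar{u} \cdot J u$ is positive definite. The symbol of $\hat{K}$ is injective, so $\hat{K}^\dagger J \hat{K}$ is elliptic, and we can define
\begin{equation}
K_1 \equiv C J \hat{K} ( \hat{K}^\dagger J \hat{K} )^{-1} , \qquad K_2 \equiv K_1 - \frac{1}{2} \hat{K} K_1^\dagger C^{-1} K_1 .
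\end{equation}
Equation~\eqref{eq:isotropic} gives $\hat{K}^\dagger C^{-1} K_2 \simeq 1$ and $K_2^\dagger C^{-1} K_2 \simeq 0$. It follows that the operator of order zero
\begin{equation}
\pi \equiv 1 - \big( \hat{K} K_2^\dagger + K_2 \hat{K}^\dagger \big) C^{-1}
\end{equation}
satisfies $\pi^2 \simeq \pi$, $\pi C \simeq C \pi^\dagger$, $\pi \hat{K} \simeq 0$ and $\hat{K}^\dagger C^{-1} \pi \simeq 0$. In particular,
\begin{equation}
\label{eq:witt}
C \simeq \pi C \pi^\dagger + \hat{K} K_2^\dagger + K_2 \hat{K}^\dagger .
\end{equation}

The principal symbol $\pi_0$ of $\pi$ is an $\eta$-orthogonal projector. Its range lies in $\mathcal{G}_k^\perp$ and meets $\mathcal{G}_k$ only in zero, so $\eta$ is positive definite on it by (K1). The principal symbol of $\pi C \pi^\dagger$ is therefore positive semidefinite, with kernel $\ker \pi_0^\dagger$. Let $J'$ be a symmetric operator with principal symbol $J / \lvert \bm{k} \rvert$. Then
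\begin{equation}
C' \equiv \pi C \pi^\dagger + (1-\pi) J' (1-\pi)^\dagger
\end{equation}
has a positive definite principal symbol, and hence $C' \simeq R J R^\dagger$ for some $R$ of order $-1/2$. To see this, choose an elliptic $R$ that matches the principal symbol. A symmetric error $e = C' - R J R^\dagger$ is lowered by one order upon adding $\frac{1}{2} e (R^\dagger)^{-1} J$ to $R$, and these corrections can be summed asymptotically.

Since $\pi C' \pi^\dagger \simeq \pi C \pi^\dagger$, Eqs.~\eqref{eq:factor}, \eqref{eq:intertwine} and~\eqref{eq:witt} combine to
\begin{equation}
W = ( V \pi R ) J ( V \pi R )^\dagger + \cK \Xi + \Xi^\dagger \cK^\dagger + s_3 , \qquad \Xi \equiv V_\gh K_2^\dagger V^\dagger ,
\end{equation}
with a smooth kernel $s_3$. The first term is nonnegative and the next two vanish on $\mathcal{T}$. We have thus shown that
\begin{equation}
\label{eq:almost}
( j, W j ) \geq - \lvert ( j, s_3 j ) \rvert \quad\text{for all } j \in \mathcal{T} .
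\end{equation}

\subsection{Exact positivity}

Fewster and Strohmaier~\cite{fs} observed that by (A2) every smooth kernel is dominated by a positive one. Write $s_3 = \sum_i \kappa_i \, a_i ( b_i, \cdot )$, and collect the fields $\lvert \kappa_i \rvert^{1/2} a_i$ and $\lvert \kappa_i \rvert^{1/2} b_i$ into one sequence $\Theta$. This is a smooth field with values in the Hilbert space $\mathfrak{h}$ of square-summable sequences. With $\Theta[j] \equiv ( j, \Theta ) \in \mathfrak{h}$, Eq.~\eqref{eq:almost} gives
\begin{equation}
\label{eq:dominated}
( j, W j ) \geq - \lVert \Theta[j] \rVert^2 \quad\text{for all } j \in \mathcal{T} .
\end{equation}
We cannot simply add the kernel built from $\Theta$ to $W$, since that would destroy the field equation and the Ward identities.

However, by Eq.~\eqref{eq:null} the left-hand side of Eq.~\eqref{eq:dominated} does not change when an element of $\mathcal{T}_0$ is added to $j$. We may therefore optimize the right-hand side, as in the theory of shorted operators~\cite{at}:
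\begin{equation}
\label{eq:shorted}
( j, W j ) \geq - \inf_{j_0 \in \mathcal{T}_0} \lVert \Theta[j + j_0] \rVert^2 = - \lVert \Theta^\perp[j] \rVert^2 .
\end{equation}
Here $\Theta^\perp$ is obtained from $\Theta$ by projecting in $\mathfrak{h}$ onto the orthogonal complement of $\Theta[\mathcal{T}_0]$. The projector is bounded and independent of the point, so $\Theta^\perp$ is still smooth. By construction $\Theta^\perp[P_0 u] = 0$ for all test fields $u$, which means that $P_0 \Theta^\perp = 0$.

It remains to bring this solution into Feynman gauge. The right inverse~\eqref{eq:rightinverse} of $\Box$ is continuous on smooth fields, and by nuclearity it extends to $\mathfrak{h}$-valued ones. We set
\begin{equation}
\Theta' \equiv \Theta^\perp + \cK G^\vartheta \cK^* \Theta^\perp .
\end{equation}
Equation~\eqref{eq:system} gives $\cK^* \Theta' = 0$ and $P_0 \Theta' = 0$, and hence $\Box \Theta' = 0$. For $j \in \mathcal{T}$ we have $\Theta'[j] = \Theta^\perp[j]$. The kernel $s_4 \equiv \sum_i \Theta'_i ( \Theta'_i, \cdot )$ is thus a smooth nonnegative bisolution with $\cK^* s_4 = 0$, and the same holds for $\bar{s}_4$. The replacement
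\begin{equation}
W \to W + s_4 + \bar{s}_4
\end{equation}
preserves Eqs.~\eqref{eq:bisolution} and~\eqref{eq:ward}, and by Eq.~\eqref{eq:shorted} it achieves Eq.~\eqref{eq:positive}. We conclude that \emph{whenever Eq.~\eqref{eq:higuchi} holds, there is a quasifree Hadamard state that satisfies the Ward identities.}

\subsection{The Higuchi bound}
\label{sec:nogo}

In the remaining range $m > 0$, $\omega < 0$, the obstruction is local. Let $W_\FP$ be any two-point distribution of the gauge-invariant field $U \Phi$ on an open subset of $\cM$. We assume that it has the commutator determined by $G_\FP$ and satisfies the Hadamard condition, in the weak sense that both covectors in $\WF(W_\FP)$ are null and future pointing. The kernel $\cU W \cU^\dagger$ has the same properties for any Hadamard bisolution $W$ of $\eta \Box$. The difference of the two is invariant under the exchange of its arguments. This exchange turns future pointing covectors in $\WF$ into past pointing ones, so the difference is smooth.

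We now contract $W_\FP$ with $\hat{n}^\mu \hat{n}^\nu$ at both points and restrict it to a piece of a Cauchy surface inside the open set. The result is a scalar pseudodifferential operator. Its leading part comes from the four derivatives in the last term of Eq.~\eqref{eq:N}, and by Section~\ref{sec:cauchy} its principal symbol is
\begin{equation}
\frac{4 (n-2)}{\omega m^4} \frac{( k \cdot \hat{n} )^4}{2 \lvert \bm{k} \rvert} = \frac{2 (n-2)}{\omega m^4} \lvert \bm{k} \rvert^3 < 0 .
\end{equation}
The associated quadratic form is thus negative on a rapidly oscillating test function $f$ on $\Sigma$. Since the normal of $\Sigma$ is not null, this value is the limit of $( j, W_\FP j )$ for smooth test tensors $j$, obtained by mollifying $f \hat{n}^\mu \hat{n}^\nu \delta_\Sigma$ in time. Hence \emph{for $0 < m^2 < 2 \Lambda/(n-1)$ there is no Hadamard state, not even in an arbitrarily small region.}

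\section{Heat kernel expansion of propagators}
\label{sec:expansion}

It remains to carry the result from Feynman gauge to all gauges. Let $m > 0$ and assume that $\omega \, p(z)$ is not the zero polynomial. We use the decoupled variables of Eq.~\eqref{eq:decoupled}.

For $u$ we take $W_\FP \equiv \cU W \cU^\dagger$, with $W$ from Section~\ref{sec:states}. Since $P_\FP \, \cU = \iota^\dagger P_0$ and $\cU \cK = 0$, the adjoint of Eq.~\eqref{eq:null} gives $P_\FP W_\FP = 0$. By Eq.~\eqref{eq:N}, $W_\FP$ has the right commutator, so it is a Hadamard bisolution of $P_\FP$. For $\omega > 0$ it is nonnegative, because $\cU^\dagger$ maps test tensors into $\mathcal{T}$.

For $(\psi,B)$, the entries of Eq.~\eqref{eq:quartet} consist of differential operators and rational functions of $L$. They therefore have a Feynman kernel, which we choose with vanishing $BB$ entry. Section~\ref{sec:bisolutions} turns it into a Hadamard bisolution. The $BB$ entry remains zero, since by the triangular form of Eq.~\eqref{eq:quartet} the $B \psi$ entry of $1 - G^\vartheta P$ vanishes. We define the ghost two-point functions by
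\begin{equation}
\langle c \, \bar{c} \rangle \equiv - \langle \psi B \rangle , \qquad \langle \bar{c} \, c \rangle \equiv \langle B \psi \rangle ,
\end{equation}
and set all remaining ones to zero. The ghost functions solve the ghost equations and have the anticommutator determined by $G_\gh = - Q^{-1}$. The Ward identities are now immediate, because the expectation values of
\begin{equation}
\mathsf{s} ( \psi \bar{c} ) = c \bar{c} + \psi B , \qquad \mathsf{s} ( B \bar{c} ) = B B , \qquad \mathsf{s} ( u \bar{c} ) = u B
\end{equation}
vanish, as do those for the opposite ordering.

We return to $\Phi$ with the local map~\eqref{eq:redef}. The gauge-invariant field $U \Phi = u - Z^\dagger B$ has the two-point function $W_\FP$. By Eq.~\eqref{eq:split}, every gauge-invariant linear observable is a smearing of this field. The time-ordered propagators are Feynman kernels for Eqs.~\eqref{eq:ghostprop} and~\eqref{eq:fieldprop}, and by uniqueness they can be expanded term by term with Eq.~\eqref{eq:rational}. This gives
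\begin{subequations}
\label{eq:main}
\begin{align}
G^\Fey_{\Phi\Phi} &\sim \iota \Big( 2 - \frac{2}{n-2} g \tr \Big) \mathcal{H}^{(2)}\Big[ \frac{1}{z - M^2} \Big] \iota^\dagger + \mathsf{D}_1 \mathcal{H}^{(1)}[ \tilde{\bm{v}} ] \, \mathsf{D}_1^\dagger + \mathsf{D}_0 \mathcal{H}^{(0)}[ \bm{s} ] \, \mathsf{D}_0^\dagger , \\
G^\Fey_\gh &\sim - \diag\big( \mathcal{H}^{(1)}[r], 0 \big) + \fd \, \mathcal{H}^{(0)}[ \bm{c} ] \, \fd^\dagger , \\
G^\Fey_{\Phi B} &= - K G^\Fey_\gh , \qquad G^\Fey_{BB} = 0 ,
\end{align}
\end{subequations}
where an adjoint operator on the right stands for the operator itself acting at $x'$. Collecting the results of Sections~\ref{sec:fields} and~\ref{sec:states}, we have proved the following.

\medskip
\noindent\textbf{Theorem.} \emph{Let $\cM$ be a globally hyperbolic Einstein spacetime of dimension $n \geq 3$.}
\begin{enumerate}
\item \emph{For $m > 0$, the gauge-fixed theory has retarded and advanced propagators if and only if $\omega \neq 0$ and the polynomial~\eqref{eq:p} is not zero. They are given by Eqs.~\eqref{eq:ghostprop}, \eqref{eq:fieldprop} and~\eqref{eq:wardret}.}
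\item \emph{In each of these gauges there are Hadamard two-point functions that satisfy the field equations, commutation relations and Ward identities exactly, and whose time-ordered propagators have the expansion~\eqref{eq:main}. For $\omega > 0$ they can be chosen to define one and the same state on the gauge-invariant observables for all gauges.}
\item \emph{The massless and partially massless theories have quasifree Hadamard states, whose Feynman gauge two-point functions satisfy the Ward identities exactly.}
\item \emph{For $0 < m^2 < 2 \Lambda/(n-1)$ there is no Hadamard state.}
\end{enumerate}

At each order, Eq.~\eqref{eq:main} involves only the minimal coefficients $A^{(s)}_k$, multiplied by rational functions of the gauge parameters. Their coincidence limits for $k \leq 2$ are listed in Ref.~\onlinecite{ffl}, where the Feynman gauge tensor coefficients refer to $L + \ell$. As an example, expanding Eq.~\eqref{eq:s44} for $a \neq 0$ gives
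\begin{equation}
\begin{split}
G^\Fey_{\phi\phi} &\sim \frac{n-2}{\omega} \sqrt{\Delta} \left( I_0 + A^{(0)}_1 I_1 \right) \\
&\quad- m^2 \sqrt{\Delta} \left[ \frac{n - 2 (n-2) \beta}{\omega} - \alpha + \frac{2 (1-\gamma)}{a} \Big( \frac{(n-2) (\sigma-\lambda)}{\omega} - 1 \Big) \right] I_1 + \cdots .
\end{split}
\end{equation}
In the family~\eqref{eq:fflgauge} the square bracket reduces to $n/\omega - \alpha$, as in Ref.~\onlinecite{ffl}.

\section{Discussion}
\label{sec:discussion}

We have extended the propagators of massive gravity and their heat kernel expansion from three gauge parameters to all seven, and identified the parameter values for which no propagator exists. The computation is short because a local change of variables separates the Fierz--Pauli field from a BRST quartet in every gauge. The same separation answers the question of gauge dependence for composite operators built from $U \Phi$. Both the two-point function of this field and its singular part are independent of the gauge parameters, and so are the expectation values renormalized by point splitting.

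We have also shown that the expansion belongs to a state exactly when the Higuchi bound holds. The proof separates the ultraviolet from the infrared. At short distances only the sign of the norm of the physical polarizations matters. All remaining errors are smooth, and they can be removed because we allow the corrections to grow arbitrarily at spatial infinity.

For $m = 0$ this extends the existence results of Refs.~\onlinecite{gerard,gmolw} to all globally hyperbolic Einstein spacetimes. The existence proof in Section~\ref{sec:states} uses only the identities~\eqref{eq:system} for normally hyperbolic operators, the injectivity of the symbol of $\cK$, and the properties (K1) and (K2). These also hold for Yang--Mills theory with a compact gauge group, linearized around any solution, with $\eta = 1$ and $\cK$ the background covariant derivative. The proof therefore gives Hadamard states there as well, without the restrictions on the background made in Refs.~\onlinecite{gwym,cmss}.

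The generality has a price. Our states are not claimed to be pure or invariant under isometries, we have no bounds on them at large distances, and we have not shown that they can be chosen continuously in $m$. The constructions for special backgrounds cited above give more detailed information. We have also kept the background on shell throughout. Natural next steps are to study the massless limit at the level of states, and to use these states as the starting point of perturbation theory.

\end{document}
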